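\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\im}{im}

\begin{document}

\title{Two-Degenerate Graphs That Are Not Ramsey Size-Linear}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
It is shown that the graph $K_4^*$, obtained from $K_4$ by subdividing one
edge, satisfies $R(K_4^*,K_t)\geq t^{2+c}$ for some $c>0$ and all large $t$.
Thus $K_4^*$ is not Ramsey size-linear, which answers in the negative two
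questions raised by Erd\H{o}s, Faudree, Rousseau and Schelp in 1993. More
generally, a maximal $2$-degenerate graph $H$ satisfies $R(H,K_t)=O(t^2)$ if
and only if it is a $2$-tree. The proof turns an $H$-free graph whose
neighborhoods have small independence ratio into an $H$-free graph with small
independence number. It uses a random construction over the geometry of
Hermitian matrices, which is analyzed by revealing it gradually.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

\subsection{Notation and Definitions}

All graphs are finite and simple. We write $\alpha(G)$ for the independence
number of $G$ and $\Gamma_G(v)$ for the set of neighbors of a vertex $v$. A
graph is \emph{$H$-free} if it has no subgraph, induced or not, isomorphic to
$H$. The \emph{Ramsey number} $R(H,K)$ is the least $n$ such that the
complement of every $H$-free graph on $n$ vertices contains $K$. Logarithms
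are natural, and $(N)_s=N(N-1)\cdots(N-s+1)$. An event holds \emph{with high
probability (w.h.p.)} if its probability tends to $1$ as the size of the
construction grows.

We often use the following form of the Chernoff bound (see, e.g., \cite{AS}).
If $Z$ is a sum of independent random variables with values in $[0,b]$, and
$E[Z]\leq\mu$, then
\begin{equation}
\label{eq:chernoff}
\Pr(Z>2\mu)\leq e^{-\mu/(3b)} .
\end{equation}

The following notion is due to Erd\H{o}s, Faudree, Rousseau and Schelp
\cite{EFRS}.

\begin{definition}
A graph $H$ is \emph{Ramsey size-linear} if there is a constant $C$ such that
$R(H,K)\leq Cm$ for every graph $K$ with $m$ edges and no isolated vertices.
\end{definition}

In particular, such a graph satisfies $R(H,K_t)=O(t^2)$. We study this
inequality for the following graphs.

\begin{definition}
\label{def:max2deg}
A graph is \emph{maximal $2$-degenerate} if its vertices can be ordered as
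$v_1,\ldots,v_h$ so that $v_1v_2$ is an edge and each of $v_3,\ldots,v_h$ has
exactly two earlier neighbors. It is a \emph{$2$-tree} if the order can be
chosen so that these two neighbors are always adjacent.
\end{definition}

In a maximal $2$-degenerate graph any $a\geq2$ vertices span at most $2a-3$
edges, with equality for $a=h$. A triangle is determined by its last vertex,
so such a graph has at most $h-3$ triangles unless it is a $2$-tree. The
smallest example which is not a $2$-tree is $K_4^*$, the graph with five
vertices and seven edges obtained from $K_4$ by subdividing one edge.

Finally, we define the local quantity on which the proof is based.

\begin{definition}
The \emph{local independence ratio} of a graph $F$ with at least one edge is
\[
\lambda(F)=\frac{\sum_{i\in V(F)}\alpha\big(F[\Gamma_F(i)]\big)}
{\sum_{i\in V(F)}\deg(i)} .
\]
\end{definition}

\subsection{Background and our contribution}

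Whether a connected graph with $h$ vertices is Ramsey size-linear is decided
by its number of edges, unless this number lies between $h+2$ and $2h-3$. We
briefly review what is known on the two sides.

\subsubsection*{Known upper bounds}
It is proved in \cite{EFRS} that every connected graph with $h$ vertices and
at most $h+1$ edges is Ramsey size-linear. So is every graph obtained from a
tree by adding a vertex adjacent to all others, and these graphs have $2h-3$
edges. Further examples were found by Balister, Schelp and Simonovits
\cite{BSS}. Brada\v{c}, Gishboliner and Sudakov \cite{BGS} showed that all
subdivisions of $K_4$ with at least six vertices are Ramsey size-linear, and
that $R(H,K_t)=O(t^w)$ if $H$ has treewidth $w$.

\subsubsection*{Known lower bounds}
If $H$ has $h\geq3$ vertices and $e$ edges, the probabilistic method gives
\begin{equation}
\label{eq:spencer}
R(H,K_t)=\Omega\Big((t/\log t)^{\frac{e-1}{h-2}}\Big),
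\end{equation}
see \cite{Spencer,EFRS}. Hence a graph with $e\geq2h-2$ is not Ramsey
size-linear, and neither is any graph containing it. Erd\H{o}s, Faudree,
Rousseau and Schelp asked whether this is the only obstruction.

\begin{question}[\cite{EFRS}; Problem 566 in \cite{Bloom}]
\label{q:general}
Suppose that any $a\geq2$ vertices of $H$ span at most $2a-3$ edges. Must $H$
be Ramsey size-linear?
\end{question}

The exponent in \eqref{eq:spencer} has been improved for several graphs,
including cliques \cite{MV,Bradac} and odd cycles \cite{CJMPS}. For these
graphs, however, it was already known on which side of $2$ the exponent lies.

\subsubsection*{A special case - the graph $K_4^*$}
The same authors singled out three test cases: $K_{3,3}$, the cube $Q_3$, and
the smallest undecided graph $K_4^*$.

\begin{question}[\cite{EFRS}; part of Problem 567 in \cite{Bloom}]
\label{q:special}
Is $K_4^*$ Ramsey size-linear?
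\end{question}

It is shown in \cite{BGS} that $R(K_4^*,K)$ is linear in the number of edges
of $K$ when $K$ is bipartite and has no isolated vertices. For cliques, the
best bounds we are aware of are
\[
t^2/(\log t)^{O(1)}\leq R(K_4^*,K_t)\leq O(t^{5/2}),
\]
where the lower bound follows from \eqref{eq:spencer} (see also \cite{BK})
and the upper bound is from \cite{BGS}.

\subsubsection*{The main contribution}
We show that the answer to both questions is negative.

\begin{thm}
\label{thm:main}
Let $H$ be a maximal $2$-degenerate graph which is not a $2$-tree. There
exists $c_H>0$ such that for all sufficiently large $t$:
\begin{equation}
R(H,K_t)\geq t^{2+c_H}.
\end{equation}
In particular, $K_4^*$ is not Ramsey size-linear.
\end{thm}

This determines which maximal $2$-degenerate graphs satisfy
$R(H,K_t)=O(t^2)$. It also implies that $K_4^*$ is a minimal graph which is
not Ramsey size-linear. Wigderson \cite{Wig} proved non-constructively that
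there are infinitely many such graphs, and asked for an explicit one other
than $K_4$.

One step of our analysis draws on the work of Alon and Ben-Eliezer \cite{AB} on local and
global colorability. They showed that a random graph which is far too dense to
have large girth still has very simple balls. Their method is to reveal a
ball in stages, deciding first how many edges leave each vertex and only later
where these edges go. In Lemma \ref{lem:reveal} we apply this method to a random hypergraph whose edges
carry copies of a small graph $F$. The passage from local to global goes here
in the opposite direction: the neighborhoods in $F$ are made hard to color,
and this is what pushes the independence number below $\sqrt n$.

Several other ideas are borrowed. Superimposing two blown-up random
structures, and discarding the edges of each that close a triangle with the
other, is due to Hefty, Horn, King and Pfender \cite{HHKP}. Campos, Jenssen,
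Michelen, Pfender and Sahasrabudhe \cite{CJMPS} obtained a polynomial gain in
this way, and our use of open pairs and of Lemma \ref{lem:grid} follows
theirs. Placing graphs on the lines of a finite geometry appears in
\cite{DR,Conlon,MV}.

A blow-up cannot be used in our setting, since a blown-up triangle contains
$K_4^*$. The main new point is to replace it by the Hermitian forms graph
(see \cite[Section 9.5]{BCN}), which combines three properties. Its triangles
lie on lines, its pairs at distance two have far more common neighbors than a
line has points, and its large sets of diameter two are covered by few lines.

\subsection{Paper Structure}
\begin{itemize}
\item Section \ref{sec:geometry} collects the facts we need about Hermitian
matrices.
\item Section \ref{sec:local} proves a local version of Theorem
\ref{thm:main}: there are $H$-free graphs with polynomially small local
independence ratio.
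\item Section \ref{sec:global} contains the main part of the proof, which
converts such a graph into one with small independence number.
\item Section \ref{sec:trees} deals with $2$-trees and with the minimality of
$K_4^*$.
\item Section \ref{sec:final} discusses the problems that remain open.
\end{itemize}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Geometry of Hermitian Matrices}
\label{sec:geometry}

Let $q$ be a prime. For a matrix $X$ over $\FF_{q^2}$, let $X^*$ be its
transpose with all entries raised to the power $q$, and let $\im X$ be its
column space. Let $\cM$ be the set of all $6\times6$ matrices with $X^*=X$.
Its $q^{36}$ elements are called \emph{points}.

\subsection{Points and lines}
Let $Q$ be a $6\times a$ matrix with independent columns. The map
$Y\mapsto QYQ^*$ is a rank-preserving bijection from the $a\times a$ Hermitian
matrices onto the points $X$ with $\im X\subseteq\im Q$. (Extend $Q$ to an
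invertible matrix and change basis.) So there are $q^{a^2}$ such points. Since
$\FF_{q^2}^6$ has $O(q^{16})$ subspaces of dimension two,
\begin{equation}
\label{eq:ball}
|\{X\in\cM:\rank X\leq2\}|=O(q^{20}).
\end{equation}
Considering block diagonal matrices $Y$, we also get
\begin{equation}
\label{eq:additive}
\im X\cap\im X'=\{0\}\quad\Longrightarrow\quad
\rank(X-X')=\rank X+\rank X' .
\end{equation}

A \emph{line} is a set $\{X+\beta yy^*:\beta\in\FF_q\}$, where $X\in\cM$ and
$y\in\FF_{q^2}^6$ is nonzero. Its \emph{direction} is the span of $y$. The
number of directions is $\theta=(q^{12}-1)/(q^2-1)$, so
$q^{10}\leq\theta\leq2q^{10}$. Two distinct points are collinear exactly when
their difference has rank one, and then they lie on a unique line.

\begin{lem}
\label{lem:triangle}
Three distinct points which are pairwise collinear lie on one line.
\end{lem}
\begin{proof}
Translate one of them to $0$. The other two have rank one, and by
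\eqref{eq:additive} they have the same image.
\end{proof}

\subsection{Sets of small diameter}

\begin{lem}
\label{lem:helly}
Let $\mu$ be a probability measure on $\cM$ in which every union of at most
$\theta$ lines has measure less than $1/100$. If $U,U'$ are independent
samples from $\mu$, then $\Pr(\rank(U-U')\geq3)\geq1/100$.
\end{lem}

\begin{proof}
Assume otherwise. Take independent samples $U_0,U_1,U_2,U$ and put
$W_1=U_1-U_0$, $W_2=U_2-U_0$, $W=U-U_0$. Consider the following conditions.
\begin{enumerate}[label=(\roman*)]
\item All six differences between the samples have rank at most two.
\item $W_1,W_2,W$ have rank at least two.
\item $\im W_2\not\subseteq\im W_1$ and $\im W\not\subseteq\im W_1+\im W_2$.
\end{enumerate}
Condition (i) fails with probability at most $6/100$. Condition (ii) fails
with probability at most $3/100$, since only $\theta$ lines pass through
$U_0$. If both hold then by \eqref{eq:additive} the images of $W_1,W_2,W$
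pairwise intersect nontrivially, so $\im W_1+\im W_2$ has dimension at most
three. At most $q^9\leq\theta$ points have their image in a given subspace of
dimension at most three. Hence all three conditions hold with probability at
least $89/100$. Fix $U_0,U_1,U_2$ for which they hold for a set of points $U$
of measure at least $89/100$. We reach a contradiction by covering this set
with $\theta$ lines.

Let $e$ span $\im W_1\cap\im W_2$. The space $\im W$ meets $\im W_1+\im W_2$
in dimension one, and it meets both summands. Thus $e\in\im W$.

A point of rank two whose image has basis $e,a$ can be written as
$\beta ee^*+\xi ea^*+\xi^q ae^*+\gamma aa^*$ with $\beta,\gamma\in\FF_q$.
Replace $a$ by $a+(\xi/\gamma)e$ if $\gamma\neq0$, and by $\xi^qa$ otherwise.
This brings the point to one of the forms
\[
\beta ee^*+\gamma aa^*\quad(\gamma\neq0),
\qquad\qquad
\beta ee^*+ea^*+ae^* .
\]
Write $W$ in this way, and fix such a presentation of $W_1$, marking its
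parameters by the subscript $1$. By (iii) the vectors $e,a,a_1$ are
independent, so by (i) the $3\times3$ matrix of $W-W_1$ with respect to them
is singular. If $W$ and $W_1$ had different forms, its determinant would be
$\pm\gamma$ or $\pm\gamma_1$. So they have the same form.

If it is the first form, the matrix is diagonal with entries
$\beta-\beta_1,\gamma,-\gamma_1$. Then $\beta=\beta_1$, and $W$ lies on one of
the $\theta$ lines through $\beta_1ee^*$. In the second form, adding a
multiple of $e$ to $a$ has the same effect as changing $\beta$. So all points
of this form are covered by $q^{10}\leq\theta$ lines whose direction is the
span of $e$.
\end{proof}

\subsection{A sparse set of points}
Given $S\subseteq\cM$, call $X\in S$ \emph{lonely} in a direction if the line
through $X$ in this direction contains no other point of $S$.

\begin{lem}
\label{lem:S}
Let $q$ be large and $q^{-1/10}\leq\delta\leq1/8$. There exists
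$S\subseteq\cM$ such that:
\begin{enumerate}[label=(\alph*)]
\item $\delta q^{35}/2\leq|S|\leq2\delta q^{35}$.
\item For each $X\in\cM$, only $O(\delta q^{19})$ points $X'\in S$ have
$\rank(X-X')\leq2$.
\item In each direction, at most $4\delta|S|$ points of $S$ are not lonely.
\item Each point of $S$ is lonely in at least $3\theta/4$ directions.
\end{enumerate}
\end{lem}

\begin{proof}
Put each point in $S$ independently with probability $\delta/q$. Then (a)
holds w.h.p.\ by Chebyshev's inequality. For the other parts we use
\eqref{eq:chernoff} and a union bound over the points or the directions. For
(b), the expectation is bounded using \eqref{eq:ball}. For (c), the $q^{35}$
lines in a given direction contribute independent amounts, each at most $q$
and with expectation at most $\delta^2$. For (d), the lines through a given
point contain another point of $S$ independently, each with probability at
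most $\delta$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Upper Bound For the Local Independence Ratio}
\label{sec:local}

\begin{thm}
\label{thm:local}
Let $H$ have $h$ vertices, $2h-3$ edges and at most $h-3$ triangles. There
exists $0<c\leq1/2$ such that for every large $d$ there is an $H$-free graph
$F$ on $s=64^d$ vertices, with average degree at least $1$ and
\begin{equation}
\lambda(F)\leq s^{-2c}.
\end{equation}
\end{thm}

We use a stochastic Kronecker graph (see \cite{MX}), in which triangles are
much more common than the density suggests. A similar effect in random
geometric graphs is exploited in \cite{LMSY}, and a sparsified graph on the
cube is used in \cite{OpenAI} for the Tur\'an problem of $2$-degenerate
graphs.

\begin{proof}
Put $\epsilon=1/(2h)$, $\rho=\min\{\epsilon^2/128,\,4^{-h}/6\}$ and
$\Lambda=e^{\rho^3d}$, and define $p>0$ by $sp^2=\Lambda^{\epsilon-1}$. For
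$x,y\in\{-1,1\}^d$ let
\[
K(x,y)=\prod_{i=1}^d(1+\rho x_iy_i).
\]
Note that $K\leq2^d$ and $p\leq8^{-d}$. Take $s$ vertices and label them by
$\{-1,1\}^d$, using all labels equally often. Let $F_0$ be the random graph in
which two vertices with labels $x,y$ are adjacent with probability $pK(x,y)$,
independently. The average of $K$ is $1$, so w.h.p.\ $F_0$ has at least
$s^2p/3$ edges.

\paragraph{Neighborhoods in $F_0$}
Fix a vertex $w$. By symmetry assume that its label is $(1,\ldots,1)$. Call a
vertex \emph{typical} for $w$ if its label satisfies
$\sum_ix_i\geq(1-\epsilon/8)\rho d$. Under the distribution
$2^{-d}\prod_i(1+\rho x_i)$ the coordinates are independent with mean $\rho$.
By Hoeffding's inequality, the expected number of non-typical neighbors of $w$
is thus at most $sp\,e^{-\epsilon^2\rho^2d/128}\leq sp/\Lambda$. By Markov's
inequality, their total number over all $w$ is w.h.p.\ at most
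$s^2p\Lambda^{-1/2}$.

Let $A$ be a set of $a=\lceil sp\Lambda^{-\epsilon/4}\rceil\geq7^d$ vertices
typical for $w$. For $T\subseteq[d]$, let $m_T$ be the average of
$\prod_{i\in T}x_i$ over the vertices of $A$. The average of $K$ over
$A\times A$ is $\sum_T\rho^{|T|}m_T^2$. On the other hand,
$\sum_T\rho^{2|T|}m_T$ is the average over $A$ of
\[
\prod_i(1+\rho^2x_i)\geq\exp\Big(\rho^2\sum_ix_i-\rho^4d\Big)
\geq\Lambda^{1-\epsilon/4}.
\]
Since $\sum_T\rho^{3|T|}=(1+\rho^3)^d\leq\Lambda$, the Cauchy-Schwarz
inequality gives
\[
\sum_T\rho^{|T|}m_T^2\geq
\frac{\big(\sum_T\rho^{2|T|}m_T\big)^2}{\sum_T\rho^{3|T|}}
\geq\Lambda^{1-\epsilon/2}.
\]
The diagonal of $A\times A$ contributes at most $2^d/a\leq1/2$ to this
average. So the expected number of edges in $A$ is at least
$pa^2\Lambda^{1-\epsilon/2}/4\geq a\Lambda^{\epsilon/4}/4$, and $A$ is
independent with probability at most $\exp(-a\Lambda^{\epsilon/4}/4)$. There
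are at most $s^{a+1}$ choices of $w$ and $A$, so w.h.p.\ no such set is
independent. Hence w.h.p.
\begin{equation}
\label{eq:F0}
\sum_w\alpha\big(F_0[\Gamma_{F_0}(w)]\big)\leq sa+s^2p\Lambda^{-1/2}
=O(s^2p\Lambda^{-\epsilon/4}).
\end{equation}

\paragraph{Removing the copies of $H$}
Let $J$ be a graph with $m\leq h+1$ vertices, $2m-3$ edges and at most $m-3$
triangles. For independent uniform signs $z_u$, the expectation of
$\prod_{uv\in E(J)}(1+\rho z_uz_v)$ is the sum of $\rho^{|E'|}$ over all
$E'\subseteq E(J)$ in which every degree is even. Such a set is empty, is a
triangle, or has at least four edges. So the sum is at most
$1+(m-3)\rho^3+4^h\rho^4$, and the expected number of labelled copies of $J$
in $F_0$ is at most
\[
s^mp^{2m-3}\Lambda^{m-3+1/6}
=s^2p\,\Lambda^{(m-2)\epsilon-5/6}\leq s^2p\Lambda^{-1/3}.
\]
Fix an edge $f$ of $H$, and obtain $H^+$ by adding a vertex adjacent to the
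two ends of $f$. The last estimate applies to $H$ and to $H^+$, so w.h.p.\
each of them has at most $s^2p\Lambda^{-1/4}$ labelled copies.

Let $F$ be obtained from $F_0$ by deleting the image of $f$ in every labelled
copy of $H$. Then $F$ is $H$-free and has at least $s^2p/4\geq s$ edges. The
deletions increase the sum in \eqref{eq:F0} by at most the number of pairs
consisting of a deleted edge and a common neighbor of its ends in $F_0$. This
neighbor either belongs to the corresponding copy of $H$ or extends it to a
copy of $H^+$. So the increase is at most $(h+1)s^2p\Lambda^{-1/4}$. Therefore
$\lambda(F)=O(\Lambda^{-\epsilon/4})$, and the theorem follows because
$\Lambda$ is a fixed positive power of $s$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{From Local To Global And Lower Bound For $R(H,K_t)$}
\label{sec:global}

In this section we prove the following.

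\begin{thm}
\label{thm:global}
Let $H$ be maximal $2$-degenerate, let $0<c\leq1/2$ and let $s$ be large in
terms of $c$. Suppose that $F$ is an $H$-free graph on $s$ vertices, with
average degree $\Delta\geq1$ and $\lambda(F)\leq s^{-2c}$. Then for every
integer $k$ with $s^{4200}\leq k\leq(64s)^{4200}$ there is an $H$-free graph
$G$ satisfying
\begin{equation}
|V(G)|\geq k^2s^{c/2},\qquad\alpha(G)<10^9k .
\end{equation}
\end{thm}

To deduce Theorem \ref{thm:main}, put $k=\lfloor t/10^9\rfloor$ and let $s$ be
the largest power of $64$ with $s^{4200}\leq k$. Theorems \ref{thm:local} and
\ref{thm:global} give $R(H,K_t)>k^2s^{c/2}=\Omega(t^{2+c/8400})$.

We first describe $G$ and check that it is always $H$-free. Next we reveal it
gradually to obtain its typical local properties. These imply that in a large
independent set many pairs are still available for an edge. Finally we show
that a set with many such pairs is very unlikely to be independent.

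\subsection{The construction}

\paragraph{Parameters}
Let $q$ be a prime with $s^{20}\leq q\leq2s^{20}$, so that
$k=\Theta(q^{210})$. Put $\delta=s^{-c}$ and let $S$ be given by Lemma
\ref{lem:S}. Define
\[
r=\frac{k}{\Delta\delta^2q^{10}\log q},\qquad
N=\Big\lceil\frac{k^2}{\delta|S|\log^3q}\Big\rceil,\qquad
n=N|S|,\qquad j=10^7,\qquad \ell=8jk .
\]
Since $1\leq\Delta\leq s$, $\delta^{-2}\leq s$ and $s\leq q^{1/20}$, for large
$s$ we have
\begin{gather}
q^{199}\leq r\leq q^{201},\qquad q^{385}\leq N\leq q^{386},\qquad
k^2s^{c/2}\leq n\leq q^{421},\qquad rs=O(k/q^9),\notag\\
\label{eq:key}
Nq^{36}=\Theta\Big(\frac{nq}{\delta}\Big),\qquad
\frac{r^2s^2}{Nq^{16}}=\Theta\Big(\frac{s^2\log q}{\Delta^2\delta^2q}\Big)
=o(q^{-3/4}),\qquad
\frac{k^2r\Delta}{Nq^{25}}=\Theta(k\log^2q).
\end{gather}

\begin{lem}
\label{lem:grid}
There are a set $V$ of $n$ vertices, a map $P:V\to S$, a partition of $V$ into
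$N$ \emph{rows} and a partition of $V$ into $N$ \emph{columns} with the
following properties. The map $P$ is a bijection from each row and from each
column onto $S$. A union of $\ell$ rows and a union of $\ell$ columns always
have fewer than $7\ell$ common vertices.
\end{lem}

\begin{proof}
Take $V=[N]\times S$ and independent random permutations $\pi_X$ of $[N]$, one
for each $X\in S$. The vertex $(x,X)$ has point $X$, row $x$ and column
$\pi_X(x)$. Given sets of $\ell$ rows and $\ell$ columns violate the condition
with probability at most
\[
\binom{\ell|S|}{7\ell}\Big(\frac{\ell}{N}\Big)^{7\ell}
\leq\Big(\frac{\ell|S|}{N}\Big)^{7\ell}\leq N^{-7\ell/3},
\]
as $\ell|S|/N=O(q^{-140})$. There are at most $N^{2\ell}$ choices of these
sets.
\end{proof}

Fix this structure. From now on rows and columns play symmetric roles.
\emph{Every definition and statement below applies also with the two
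interchanged.}

\paragraph{Blocks}
A \emph{potential row block} is a sequence $g=((x_i,A_i))_{i\in V(F)}$ of
\emph{entries}, where the $x_i$ are distinct rows and $A_i\in\cM$. We say that
$g$ \emph{contains} the rows $x_i$, and that $x_i$ and its vertices have
\emph{position} $i$ in $g$. For a vertex $u\in x_i$ and a row $z=x_l$ put
\[
P_g(u)=P(u)+A_i,\qquad P_{g,z}(u)=P_g(u)-A_l .
\]
Thus $P_{g,z}(w)=P(w)$ for $w\in z$.

Choose each potential row block and each potential column block independently
with probability
\[
\sigma=\frac{rN}{s\,(N)_s\,q^{36s}} .
\]
The chosen ones are called \emph{blocks}. The expected number of blocks with a
given row at a given position is $r/s$. A row block is \emph{clean} if it
shares at most one row with every other row block.

For a row $z$, let $B(z)$ be the union of the other rows that share a block
with $z$. Let $\Gamma(z)\subseteq B(z)$ be the union of the rows $x$ for which
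some clean block has $x$ and $z$ at positions adjacent in $F$. If
$u\in\Gamma(z)$ then exactly one block $g$ contains both $z$ and the row of
$u$, and we write $P_z(u)=P_{g,z}(u)$.

\begin{definition}
A \emph{row bridge} between vertices $u$ and $v$ is a triple $(g,z,g')$, where
$z$ is a row containing neither $u$ nor $v$, the block $g$ contains $z$ and
the row of $u$, the block $g'$ contains $z$ and the row of $v$, and
\[
\rank\big(P_{g,z}(u)-P_{g',z}(v)\big)\leq2 .
\]
We allow $g=g'$. The row $z$ is the \emph{center} of the bridge. The bridge is
\emph{strong} if at least one of $u,v$ lies in $\Gamma(z)$.
\end{definition}

\begin{definition}
Let $g$ be a potential row block and $L$ a line. A vertex $u$ in a row of $g$
is \emph{single} for $(g,L)$ if $P_g(u)\in L$ and $P(u)$ is lonely in the
direction of $L$. The \emph{row cell} $C(g,L)$ consists of the single vertices
$u$ such that no other single vertex $v$ has $P_g(v)=P_g(u)$ or is joined to
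$u$ by a strong \emph{column} bridge.
\end{definition}

Each row contains at most one single vertex for $(g,L)$. So the vertices of a
cell have distinct positions, and they also have distinct values of $P_g$.

\paragraph{The graph}
The graph $G$ has vertex set $V$. For every clean row block $g$ and every line
$L$, the cell $C(g,L)$ \emph{contributes} the edge $uv$ if:
\begin{itemize}
\item $u,v\in C(g,L)$, and their positions in $g$ are adjacent in $F$;
\item no row bridge between $u$ and $v$ has both of its blocks different from
$g$.
\end{itemize}
The edges of $G$ are those contributed by the row cells and, symmetrically, by
the column cells.

\begin{lem}[validity of the construction]
\label{lem:valid}
$G$ is $H$-free.
\end{lem}

\begin{proof}
Let $u,v$ be distinct vertices of $C(g,L)$, where $g$ is a clean block.
Suppose that edges $wu$ and $wv$ are contributed by $C(g_1,L_1)$ and
$C(g_2,L_2)$, respectively. We claim that $(g_1,L_1)=(g_2,L_2)=(g,L)$.

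Assume that $g$ is a row block. If $g_1$ and $g_2$ are column blocks, let $z$
be the column of $w$. Each of $P_{g_1,z}(u)$ and $P_{g_2,z}(v)$ differs from
$P(w)$ by a matrix of rank one. So $(g_1,z,g_2)$ is a strong column bridge
between $u$ and $v$, contrary to the definition of $C(g,L)$.

We may thus assume that $g_1$ is a row block. Let $x$ be the row of $u$. As
before, $(g_1,x,g)$ is a row bridge between $w$ and $v$, and it is strong
since $w\in\Gamma(x)$. So $w$ and $v$ lie in no common column cell, and $g_2$
is a row block. Since its cell contributes $wv$, it equals $g_1$ or $g$. In
either case $g_2$ contains the three distinct rows of $u,v,w$, and as it is
clean, $g=g_1=g_2$. The points $P_g(u),P_g(v),P_g(w)$ are now distinct and
pairwise collinear, so $L=L_1=L_2$ by Lemma \ref{lem:triangle}. This proves
the claim.

Suppose that $G$ contains a copy of $H$, ordered as in Definition
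\ref{def:max2deg}. Some cell contributes $v_1v_2$. Applying the claim to
$v_3,\ldots,v_h$ in turn, this cell contributes all edges of the copy. Mapping
each vertex to its position embeds $H$ in $F$, a contradiction.
\end{proof}

\subsection{Gradually revealing the blocks}

The next lemma uses the two-phase exposure of \cite[Section 2.2]{AB}.

\begin{lem}
\label{lem:reveal}
The following hold w.h.p.
\begin{enumerate}[label=(\alph*)]
\item Each row appears at each position in at most $2r/s$ blocks. Any two rows
lie in at most $q$ common blocks.
\item $|B(z)\cap B(z')|\leq q^{55}$ for any two distinct rows $z,z'$.
\item For every set $J$ of $j$ vertices, at most $601j$ rows are centers of
bridges $(g,z,g')$ with $g\neq g'$ between two vertices of $J$.
\end{enumerate}
\end{lem}

\begin{proof}
The two quantities in (a) are binomial, with expectations $r/s$ and
$r(s-1)/(N-1)<1$. So (a) follows from \eqref{eq:chernoff}.

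Fix a set $X$ of at most $j$ rows. The \emph{trace} of a potential block
consists of its entries whose row is in $X$, together with their positions.
Reveal the blocks that meet $X$ in two phases.
\begin{description}
\item[Counting phase] Reveal how many blocks have each nonempty trace. If
there are more than $2rj$ in total then (a) fails, and we stop.
\item[Completion phase] Complete each of these traces to a potential block,
uniformly and independently. Reveal the missing entries one at a time. There
are at most $M=2rjs$ of them.
\end{description}
To get the correct distribution we must condition on the completed blocks
being distinct. Two of them coincide with probability at most $q^{-36(s-j)}$,
so this conditioning increases probabilities by a factor of at most $2$, which
we may ignore. Given the past, each new entry has a row which is uniform among
at least $N/2$ rows, and an independent uniform matrix.

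Call a new entry a \emph{repeat} if its row has already appeared. This has
conditional probability at most $2M/N$. So the number of repeats is dominated
by a binomial variable with expectation at most $q^{18}$, and by
\eqref{eq:chernoff} it is w.h.p.\ at most $2q^{18}$ for all sets
$X=\{z,z'\}$. A row inside $B(z)\cap B(z')$ is the row of a repeat, or lies in
a block containing both $z$ and $z'$. Thus
$|B(z)\cap B(z')|\leq(2q^{18}+qs)|S|$, which gives (b).

For (c), let $X$ be the set of rows meeting $J$. Call a new entry a \emph{hit}
if it has the same row $z$ as an earlier new entry of a different block, and
the two blocks form a bridge with center $z$ between two vertices of $J$.
There are at most $Mj^2$ choices for the earlier entry and the two vertices.
Each choice determines the row of the new entry. As the traces are known, it
also confines the new matrix to a translate of the set in \eqref{eq:ball}. So
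a hit has conditional probability $O(M/(Nq^{16}))$.

By \eqref{eq:key}, the number of hits is dominated by a binomial variable with
expectation at most $q^{-3/4}$. It is therefore at least $600j$ with
probability at most $q^{-450j}$. There are at most $n^j\leq q^{421j}$ sets
$J$. Every center counted in (c) belongs to $X$ or is the row of a hit, and
(c) follows.
\end{proof}

Call a family of row blocks \emph{sparse} if each row lies in at most $2r$ of
them. To form a bridge from a given vertex $u$ using a sparse family, we
choose a block, a center, a second block, a row of it, and finally a vertex of
this row. By Lemma \ref{lem:S}(b) and \eqref{eq:key}, the number of vertices
joined to $u$ by such a bridge is
\begin{equation}
\label{eq:bridges}
O(r^2s^2\delta q^{19})=O\Big(\frac{r^2s^2}{Nq^{16}}\,n\Big)\leq q^{-3/4}n .
\end{equation}

The assumption on $\lambda(F)$ is used only in the following lemma.

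\begin{lem}
\label{lem:lines}
W.h.p., for every row $z$, every line $L$ and every independent set $I$ of
$G$,
\begin{equation}
|\{u\in I\cap\Gamma(z):P_z(u)\in L\}|=O(r\Delta\delta^2).
\end{equation}
\end{lem}

\begin{proof}
Fix $z$ and $L$. First reveal all column blocks and all row blocks not
containing $z$. We may assume that both families are sparse, since otherwise
Lemma \ref{lem:reveal}(a) fails. Call two vertices \emph{related} if they are
joined by a row or column bridge made of revealed blocks. By
\eqref{eq:bridges}, each vertex is related to at most $2q^{-3/4}n$ vertices.

Let $g$ be a potential block having $z$ at position $i$. In this proof,
\emph{single} refers to the pair $(g,L+A_i)$. Let $T(g)$ be the set of
vertices $u$ with position in $\Gamma_F(i)$ and $P_{g,z}(u)\in L$. Call
$u\in T(g)$ \emph{spoiled} if it is not single, or if some other single vertex
$v$ is related to $u$ or has $P_g(v)=P_g(u)$. Let $b(g)\leq sq$ be the number
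of spoiled vertices. It is determined by $g$ and the revealed blocks.

We bound the average of $b(g)$ over all such $g$, for a fixed $i$. A
prescribed vertex outside $z$ has a prescribed position and a prescribed value
of $P_{g,z}$ with probability at most $1/((N-1)q^{36})=O(\delta/(nq))$. For
two vertices and two distinct positions, the probability is
$O(\delta^2/(nq)^2)$. There are three contributions.
\begin{itemize}
\item By Lemma \ref{lem:S}(c), at most $4\delta n$ vertices have a point which
is not lonely in the direction of $L$. They contribute $O(\delta^2\deg(i))$.
\item Pairs $u,v$ outside $z$ contribute $O(s^2/q)$ through equal values, and
$O(s^2q^{-3/4})$ through being related.
\item The row $z$ has at most one single vertex $v$, and neither $v$ nor
$P_{g,z}(v)=P(v)$ depends on $g$. It contributes $O(s/q+sq^{-3/4})$.
\end{itemize}
As $s^2q^{-3/4}\leq\delta^2$, the average is $O(\delta^2(\deg(i)+1))$.

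Now reveal the blocks containing $z$. The sum of $b(g)$ over these blocks is a
sum of independent variables in $[0,sq]$, with expectation
\[
\frac rs\sum_{i\in V(F)}O\big(\delta^2(\deg(i)+1)\big)=O(r\Delta\delta^2).
\]
By \eqref{eq:chernoff}, it is w.h.p.\ $O(r\Delta\delta^2)$ for all $z$ and
$L$.

Let $g$ be a clean block with $z$ at position $i$. The unspoiled vertices of
$T(g)$ belong to $C(g,L+A_i)$. Any other row block containing the row of one
of them avoids $z$, as $g$ is clean. So no two of them are joined by a row
bridge whose blocks both differ from $g$. Hence two of them are adjacent in
$G$ whenever their positions are adjacent in $F$, and $I$ contains at most
$\alpha(F[\Gamma_F(i)])$ of them. By Lemma \ref{lem:reveal}(a), the sum of
these bounds over all clean blocks containing $z$ is at most
$2r\Delta\lambda(F)\leq2r\Delta\delta^2$. The sets $T(g)$ of these blocks
cover all vertices counted in the lemma.
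\end{proof}

\subsection{Open pairs in independent sets}

\begin{definition}
A pair of vertices in distinct columns is \emph{open} if no block contains
both columns, and the two vertices are joined neither by a column bridge nor
by a strong row bridge. A set of vertices is \emph{open} if its vertices lie
in distinct columns and at least a fraction $1/200$ of its pairs are open.
\end{definition}

\begin{lem}
\label{lem:open}
Assume the conclusions of Lemmas \ref{lem:reveal} and \ref{lem:lines}, for
rows and for columns. Then every independent set $I$ of $\ell$ vertices in
distinct columns contains an open set of size $k$.
\end{lem}

\begin{proof}
Put $\gamma=1/(4j)$. If $|I\cap B(z)|\leq\gamma|I|$ for every row $z$, let
$I'=I$. Otherwise choose a row $z_0$ violating this, and let $I'$ be the
larger of the sets $I\cap\Gamma(z_0)$ and
$I\cap(B(z_0)\setminus\Gamma(z_0))$. In both cases $|I'|\geq k$. Moreover,
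\begin{equation}
\label{eq:light}
|I'\cap B(z)|\leq\gamma|I'|
\quad\text{for every column $z$ and every row $z\neq z_0$,}
\end{equation}
where in the first case there is no exceptional row. Indeed, for a column the
left side is at most $2rs=o(k)$, since the vertices of $I$ lie in distinct
columns. For a row in the second case it is at most $q^{55}=o(k)$, by Lemma
\ref{lem:reveal}(b). Note also that $z_0$ contains no vertex of $I'$.

Every pair in $I'$ which is not open is of one of the following three kinds.

\paragraph{Pairs with a strong bridge centered at $z_0$}
Such pairs exist only if $I'\subseteq\Gamma(z_0)$. In this case let $\mu$ be
the distribution of $P_{z_0}(u)$ for a uniform $u\in I'$. By Lemma
\ref{lem:lines}, a union of $\theta$ lines has measure
$O(\theta r\Delta\delta^2/k)=O(1/\log q)$. By Lemma \ref{lem:helly}, at least
a fraction $1/100$ of the pairs in $I'$ satisfy
$\rank(P_{z_0}(u)-P_{z_0}(v))\geq3$. So at most a fraction $99/100$ of the
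pairs are of this kind.

\paragraph{Pairs in a common row or block}
These are the pairs that lie in one row, or whose rows or columns lie in a
common block. By \eqref{eq:light}, applied to the row and the column of $u$,
each $u\in I'$ is in at most $|S|+2\gamma|I'|$ such pairs. So their fraction
is at most $2\gamma+o(1)$.

\paragraph{Other pairs}
Each remaining pair which is not open has a row or column bridge with two
distinct blocks and with center $z\neq z_0$. Fix such a center and call it the
\emph{witness} of the pair. Both vertices of the pair lie in $B(z)$. Let
$\beta$ be the fraction of pairs of this kind.

Choose a uniform subset $J\subseteq I'$ of size $j$. Call a pair of this kind
\emph{isolated} if it equals $J\cap B(z)$, where $z$ is its witness. By
\eqref{eq:light}, given that a pair lies in $J$, it is isolated with
probability at least $1/2$. Distinct isolated pairs have distinct witnesses,
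so by Lemma \ref{lem:reveal}(c) there are never more than $1202j$ of them.
Thus $\frac\beta2\binom j2\leq1202j$, and $\beta<1/1000$.

\medskip
Altogether at least a fraction $1/200$ of the pairs in $I'$ are open. By
averaging, the same holds for some subset of size $k$.
\end{proof}

\subsection{Open sets span edges}

\begin{lem}
\label{lem:switch}
W.h.p.\ no open set of size $k$ is independent in $G$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:reveal}(a) we may restrict attention to sparse families. Fix
a sparse family of row blocks, and a set $I$ of $k$ vertices in distinct
columns. Let $Y$ be the set of these columns. The column cells $C(g,L)$ are
now determined for all potential column blocks $g$.

Given a family $\cC$ of column blocks, call $g\in\cC$ \emph{effective} if one
of its cells contributes an edge inside $I$. Removing other column blocks
keeps $g$ clean and creates no bridges. Hence
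\begin{equation}
\label{eq:monotone}
\text{if $g\in\cC\subseteq\cC'$ and $g$ is effective in $\cC'$, then it is
effective in $\cC$.}
\end{equation}
Call $\cC$ \emph{bad} if it is sparse, makes $I$ open, and has no effective
block. It suffices to show that the random family of column blocks is bad with
probability $o(n^{-k})$.

Put $m=\lceil k\log q\rceil$. An \emph{extension} of a bad family $\cC$ is a
set $\cJ$ of $m$ potential blocks outside $\cC$, all of which are effective in
$\cC\cup\cJ$. By \eqref{eq:monotone}, $\cJ$ is exactly the set of effective
blocks of $\cC\cup\cJ$. So distinct pairs $(\cC,\cJ)$ have distinct unions.
The probability of the family $\cC\cup\cJ$ is at least $\sigma^m$ times that
of $\cC$. Consequently, if every bad family has at least $D$ extensions, then
\begin{equation}
\label{eq:bad}
\Pr(\text{the family is bad})\leq\frac1{D\sigma^m}.
\end{equation}
Fix a bad family $\cC$. We bound the number of its extensions from below.

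\paragraph{Candidates}
A \emph{candidate} is a potential column block $g$ with the following
properties. It contains exactly two columns of $Y$, at positions adjacent in
$F$. The vertices $u,v\in I$ in these columns form a pair which is open with
respect to $\cC$. The points $P_g(u),P_g(v)$ are distinct and lie on a line,
and both $P(u)$ and $P(v)$ are lonely in its direction. The other $s-2$
entries of $g$ are called \emph{free}.

By Lemma \ref{lem:S}(d), each open pair allows between $\theta/2$ and $\theta$
directions. So the number $Z$ of candidates satisfies
\[
Z\geq\frac1{200}\binom k2\cdot s\Delta\cdot(N-k)_{s-2}\cdot q^{36(s-1)}
\cdot\frac{\theta(q-1)}2 .
\]
Since $sk=o(N)$, \eqref{eq:key} gives
\begin{equation}
\label{eq:candidates}
\sigma Z=\Omega\Big(\frac{k^2r\Delta}{Nq^{25}}\Big)=\Omega(k\log^2q).
\end{equation}

Consider a uniformly random candidate. It uses any given open pair with
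probability $O(k^{-2})$. Given its two non-free entries, the free columns are
uniformly random distinct columns outside $Y$, and the free matrices are
uniform and independent. Thus it contains two given columns with probability
\begin{equation}
\label{eq:two}
O(k^{-2}),\qquad O\big(s/(kN)\big),\qquad\text{or}\qquad O(s^2/N^2),
\end{equation}
according as two, one or none of them lie in $Y$. All three bounds are
$O(k^{-2})$.

\paragraph{Random candidates are effective}
Let $g_1,\ldots,g_{2m}$ be independent uniform candidates. Call an index $i$
\emph{successful} if $g_i$ shares at most one column with each block of $\cC$
and with each $g_{i'}$, $i'\neq i$, and is effective in
$\cC\cup\{g_1,\ldots,g_{2m}\}$. We claim that the index $1$ is successful with
probability $1-o(1)$. Let $u,v$ and $L$ be the pair and the line of $g_1$, and
let $y,y'$ be the columns of $u,v$. There are three ways to fail.
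\begin{enumerate}
\item \emph{$g_1$ shares two columns with another block.} No block of $\cC$
contains both $y$ and $y'$. So for a block of $\cC$ one of the two shared
columns is free, and this has probability $O(s^2\cdot rs/N)=o(1)$. By
\eqref{eq:two}, the probability for the other candidates is
$O(ms^2/k^2)=o(1)$.

\item \emph{$u$ or $v$ is not in $C(g_1,L)$.} Both are single, and as their
pair is open they do not exclude each other. So a vertex $w$ in a free column
must be responsible. A prescribed vertex has a prescribed free position and a
prescribed value of $P_{g_1}$ with probability $O(1/(nq))$. So the expected
number of such $w$ with $P_{g_1}(w)\in\{P_{g_1}(u),P_{g_1}(v)\}$ is $O(s/q)$.
By \eqref{eq:bridges}, the expected number with $P_{g_1}(w)\in L$ and a row
bridge to $u$ or $v$ is $O(sq^{-3/4})$. Both are $o(1)$.

\item \emph{A column bridge not using $g_1$ joins $u$ and $v$.} As the pair is
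open, the bridge uses some $g_i$ with $i\neq1$. Condition on $g_1$. If the
other block of the bridge is in $\cC$, then $g_i$ contains one of $y,y'$
together with the center, and there are at most $4rs$ possible centers. By
\eqref{eq:two} this has probability $O(mrs/k^2)=o(1)$. If both blocks are
$g_i$, we are in the first case. If they are $g_i$ and $g_{i'}$ with
$i\neq i'$, summing \eqref{eq:two} over the center bounds the probability by
\[
O\Big(m^2\Big(k\cdot\frac1{k^4}+N\cdot\frac{s^2}{k^2N^2}\Big)\Big)=o(1).
\]
\end{enumerate}
This proves the claim.

\paragraph{Counting extensions}
By symmetry and Markov's inequality, with probability at least $1/2$ there are
at least $m$ successful indices. By \eqref{eq:monotone}, any $m$ of them give
an extension. If $\cC$ has $D'$ extensions, then $m$ prescribed indices give
one with probability at most $D'\,m!/Z^m$. Therefore
$1/2\leq4^mD'\,m!/Z^m$, and by \eqref{eq:candidates},
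\[
D'\sigma^m\geq\frac12\Big(\frac{\sigma Z}{4m}\Big)^m
=\big(\Omega(\log q)\big)^m\geq q^{500k}
\]
for large $q$. As $n\leq q^{421}$, the lemma follows from \eqref{eq:bad}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
Fix an outcome in which Lemmas \ref{lem:reveal}, \ref{lem:lines} and
\ref{lem:switch} hold, both as stated and with rows and columns interchanged.
The graph $G$ has $n\geq k^2s^{c/2}$ vertices, and it is $H$-free by Lemma
\ref{lem:valid}. By Lemmas \ref{lem:open} and \ref{lem:switch}, an independent
set meets fewer than $\ell$ columns. Symmetrically, it meets fewer than $\ell$
rows. By Lemma \ref{lem:grid} its size is less than $7\ell<10^9k$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{$2$-Trees And Minimality}
\label{sec:trees}

The exclusion of $2$-trees in Theorem \ref{thm:main} is necessary. This is a
special case of the treewidth bound in \cite{BGS}, and we include the short
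proof for completeness.

\begin{prop}
If $H$ is a $2$-tree on $h$ vertices, then $R(H,K_t)\leq(3h+3)t^2$.
\end{prop}

\begin{proof}
Let $G$ have $(3h+3)t^2$ vertices, $e$ edges and $T$ triangles, and suppose
that $\alpha(G)<t$. By Tur\'an's theorem, any $m$ vertices span at least
$m^2/(2t)-m/2$ edges. So the average degree $d$ is at least $(3h+3)t-1$.
Applying the same bound to all neighborhoods and using convexity gives
$3T\geq e(d/t-1)>3he$.

Repeatedly delete an edge that lies in fewer than $h$ triangles. This destroys
at most $he<T$ triangles. So it ends with a subgraph that has an edge, and in
which every edge lies in at least $h$ triangles. There $H$ can be embedded
greedily.
\end{proof}

\begin{cor}
A maximal $2$-degenerate graph $H$ satisfies $R(H,K_t)=O(t^2)$ if and only if
it is a $2$-tree.
\end{cor}

\begin{cor}
$K_4^*$ is not Ramsey size-linear, but all of its proper subgraphs are.
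\end{cor}

\begin{proof}
Deleting any edge of $K_4^*$ leaves a connected graph with five vertices and
six edges. By \cite{EFRS}, a connected graph with $h$ vertices and at most
$h+1$ edges is Ramsey size-linear, and this property passes to subgraphs.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Final Remarks}
\label{sec:final}

\subsection{The exponent}
Together with the upper bound of \cite{BGS}, we now have
\[
t^{2+c}\leq R(K_4^*,K_t)\leq O(t^{5/2}).
\]
The constant $c$ given by our proof is very small, and we have not tried to
optimize it. Most of the loss occurs in Theorem \ref{thm:local}. It would be
interesting to know how small $\lambda(F)$ can be for a $K_4^*$-free graph $F$
on $s$ vertices.

In terms of coloring, Theorem \ref{thm:main} gives $K_4^*$-free graphs on $n$
vertices with chromatic number at least $n^{1/2+c'}$ for some $c'>0$. By
\cite[Section 7]{AB}, a graph whose neighborhoods have bounded chromatic
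number is $O(\sqrt{n/\log n})$-colorable. So neighborhoods which are hard to
color cannot be avoided.

\subsection{Bipartite graphs}
Our argument relies on the triangles of $H$. It does not decide whether
$K_{3,3}$ and $Q_3$, the other two test cases of \cite{EFRS}, are Ramsey
size-linear. We leave these two cases open.

\end{document}
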